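\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cD}{\mathcal D}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\les}{\lesssim}
\newcommand{\ges}{\gtrsim}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\si}{\sigma}
\newcommand{\om}{\omega}
\newcommand{\ze}{\zeta}
\newcommand{\vt}{\vartheta}
\newcommand{\vr}{\varrho}
\newcommand{\vol}{\mathsf v}
\newcommand{\jb}[1]{\langle#1\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dist}{dist}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}

\begin{document}

\title[Zakharov system]{Trilinear estimates and scattering for the 3D Zakharov system in the energy space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove scattering for the 3D Zakharov system for all small data in the energy space, with no symmetry, angular regularity or spatial decay. Smallness is needed only in $H^{1/2}\times L^2\times\dot H^{-1}$. The main ingredient is a global trilinear wave--Schr\"odinger estimate, in spaces which control the flux of mass through Lipschitz hypersurfaces.
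\end{abstract}

\maketitle

\section{Introduction}

This paper has two goals. The first is to estimate, globally in time, the interaction of a wave with two Schr\"odinger waves in $\R^3$. The second is to remove the angular regularity from the scattering theorem of Guo, Lee, Nakanishi and Wang \cite{GLNW} for the Zakharov system.

\subsubsection*{Trilinear estimates}
Let $D=\sqrt{-\Delta}$, $S(t)=e^{it\Delta/2}$, $W(t)=e^{-itD}$ and
\[
\La(N,u,v)=\int_{\R^{1+3}}Nu\bar v\,dxdt.
\]
The classical Strichartz estimates give too little decay to bound $\La$. The improved estimates used in \cite{GN,GLNW,Guo} give enough, but they rely on symmetry or on averages over spheres. We work in translation invariant spaces instead. Below, $U^2$ and $V^2$ are the usual spaces adapted to the linear flows, and $N_\mu$ is the part of $N$ with frequency $\mu\le|\ze|<2\mu$.

\begin{thm}\label{thm1}
The translation invariant Banach spaces $U^2\subset U\subset V\subset V^2$ defined in Section \ref{sec2} have the following properties.

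(a) For $f\in L^2$ and $F\in L^1_{t,loc}L^2_x$,
\[
\Big\|S(t)f+\int_0^tS(t-s)F(s)ds\Big\|_U\les\|f\|_2+\sup\Big|\int F\bar v\,dxdt\Big|,
\]
where the supremum is over $v$ compactly supported in time with $\|v\|_V\le1$.

(b) For every $\mu\in2^\Z$,
\[
|\La(N_\mu,u,v)|\les(\mu^{-1/3}+\mu^{-1/4})\|N_\mu\|_{V^2}\|u\|_V\|v\|_V.
\]

(c) For every $h\in L^2$,
\[
|\La(Wh,u,v)|+|\La(Wh,v,u)|\les\|h\|_2\|u\|_U\|v\|_V.
\]
In (b) and (c) it is understood that $u,v$ have bounded spectrum and that one factor is compactly supported in time.
\end{thm}

Part (b) comes from the trilinear restriction theorem of Bejenaru \cite{Be}, which holds in $L^q$ for some $q<1$. Bejenaru, Borges and Chan \cite{BBC} recently transferred that theorem to $V^2$ and solved a quadratic Schr\"odinger equation in 3D in the critical space. Their work is the closest to ours in method. Transference by vector valued estimates is used in \cite{Ca}, and trilinear transversality is used for the local theory of the Zakharov system in \cite{BH}. In our problem transversality degenerates on a subset of the resonant set, and every dyadic distance to this subset is critical.

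Part (c) does not follow from (b), since the constant in (b) grows as $\mu\to0$, whereas an $L^2$ wave allows no loss at low frequency. The worst Schr\"odinger waves are those which travel almost at the speed of sound, and for them the interaction is nearly one dimensional. We bound the short range part of this interaction by dominating $|u|^2$ and $|v|^2$ with Lipschitz tubes. For free solutions such a domination was found by Hernandez \cite{He}; the space $V$ is designed so that Duhamel integrals retain it. For the long range part we use the curvature of the cone, together with a Cauchy--Schwarz argument of the type used for KP-I in \cite{IKT}.

\subsubsection*{Scattering for the 3D Zakharov system}
The Zakharov system \cite{Zak} is
\begin{equation}\label{Zak}
i\dot u-\Delta u=nu,\qquad \ddot n/\alpha^2-\Delta n=-\Delta|u|^2,
\end{equation}
for $(u,n):\R^{1+3}\to\mathbb C\times\R$ and a constant $\alpha>0$. We measure $(u,n,\dot n)$ in
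\[
\mathcal H^s=H^s(\R^3)\times L^2(\R^3)\times\dot H^{-1}(\R^3),
\]
so that $\mathcal H^1$ is the energy space. Local well-posedness in $\mathcal H^1$ and global existence for small data are due to Bourgain and Colliander \cite{BC}; see also \cite{GTV}.

Small energy scattering was proved for radial data by Guo and Nakanishi \cite{GN}. Hani, Pusateri and Shatah \cite{HPS} treated small, smooth and localized data. In \cite{GLNW} the symmetry was replaced by smallness of one angular derivative in $\mathcal H^1$, and Guo \cite{Guo} lowered this to any order greater than $3/4$. Spitz \cite{Sp} solved the final state problem for randomized data. The case of general small data in $\mathcal H^1$ is recorded as open in \cite{GN2,CN}, and according to \cite{CN} it was open in every translation invariant space. Our main result settles it.

\begin{thm}\label{thm2}
There is $\delta_0=\delta_0(\alpha)>0$ with the following property. If $\|(u_0,n_0,n_1)\|_{\mathcal H^{1/2}}\le\delta_0$, then \eqref{Zak} has a global solution $(u,n,\dot n)\in C(\R;\mathcal H^{1/2})$ with these data, and there are solutions $(u_\pm,n_\pm)$ of the linear system such that
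\begin{equation}\label{scat}
\lim_{t\to\pm\infty}\|(u,n,\dot n)(t)-(u_\pm,n_\pm,\dot n_\pm)(t)\|_{\mathcal H^s}=0
\end{equation}
with $s=1/2$. The maps from initial data to scattering data are bi-Lipschitz between neighborhoods of $0$ in $\mathcal H^{1/2}$. In particular the wave operators exist.

The initial data belong to $\mathcal H^1$ if and only if the scattering data do. In that case $(u,n)$ is the usual finite energy solution, and \eqref{scat} holds with $s=1$.
\end{thm}

The solution is obtained by contraction in $\mathcal H^{1/2}$, and is unique in a small ball of the space defined in Section \ref{sec5}. The Duhamel part of the wave gains a derivative at low frequency, so Theorem \ref{thm1}(b) suffices for it, while (c) handles the free part. Convergence in $\mathcal H^1$ then follows from the conservation of energy.

\subsubsection*{Notations}
The following conventions are used throughout.

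\noindent$\bullet$ The spectrum of a function is the support of its Fourier transform in $x$. The letter $\delta$ denotes small positive constants, which may change from line to line. We fix $\e=1/100$.

\noindent$\bullet$ $\chi\in C_c^\infty(-2,2)$ is even and equals $1$ on $[-1,1]$. The modulation is $|\tau+|\xi|^2/2|$ for Schr\"odinger waves and $|\tau+|\xi||$ for waves. $C_{\le\la}$ has symbol $\chi(\text{modulation}/\la)$, $C_{>\la}=1-C_{\le\la}$ and $C_\la=C_{\le\la}-C_{\le\la/2}$. The multiplier $\Pi_{\xi_0,s}$ has symbol $\chi(|\xi-\xi_0|/s)$.

\noindent$\bullet$ $\cD_\si$ is the set of dyadic cubes in $\R^3$ of side $\si$. The center of $Q$ is $\xi_Q$, and $Q^*$ is the closed cube $200Q$. The $P_Q$, $Q\in\cD_\si$, are a standard smooth partition of unity in frequency, with symbols supported in $2Q$. We write $u_Q=C_{\le\si^2}P_Qu$.

\noindent$\bullet$ In $\La(N,u,v)$ the frequencies of $N,u,v$ are $\ze,\eta$ and $\xi=\eta+\ze$. We put
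\begin{equation}\label{coord}
\om=\frac{\ze}{|\ze|},\qquad k=\frac{\xi+\eta}2=(1+\vt)\om+k_\perp,\qquad k_\perp\perp\om,\qquad\rho=|k_\perp|.
\end{equation}
Then $\frac12(|\xi|^2-|\eta|^2)-|\ze|=|\ze|\vt$, so the sum of the three modulations is at least $|\ze||\vt|$.

\section{Function spaces}\label{sec2}

\subsection{Definitions}
A step solution is a function $\sum_I1_I(t)S(t)f_I$, where the intervals $I$ form a finite partition of $\R$. The atoms of $U^p$ are the step solutions with $\sum\|f_I\|_2^p\le1$. The $V^p$ norm of a right continuous $u$ is the supremum norm plus the $p$-variation of $S(-t)u(t)$ in $L^2$. For waves we replace $S$ by $W$. We use the following standard facts, see \cite{HHK}. We have $U^p\subset V^p\subset U^q$ for $p<q$, also when $L^2$ is replaced by another Banach space. Strichartz estimates with time exponent greater than $2$ hold on $V^2$. The $C_{\le\la}$ are uniformly bounded on $U^p$ and $V^p$, and
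\begin{equation}\label{mod}
\|C_{>\la}u\|_{L^2_{t,x}}\les\la^{-1/2}\|u\|_{V^2},\qquad\|C_{\le\la}u\|_{U^2}\les\la^{1/2}\|u\|_{L^2_{t,x}}.
\end{equation}
Every $u$ with $\|u\|_{V^2}\le1$ is a sum of step solutions,
\begin{equation}\label{steps}
u=\sum_{m\ge0}u_m,\qquad u_m\text{ has }O(4^m)\text{ steps},\qquad\|u_m\|_{L^\infty L^2}\les2^{-m}.
\end{equation}
Hence a multilinear form with bound $A$ on $U^2$ and bound $B\ge A$ on $U^4$ has bound $C_\theta A^{1-\theta}B^\theta$ on $V^2$, for every $0<\theta<1$.

The \emph{frame} of $Q\in\cD_\si$ is given by the Galilean transformation and the $L^2_x$ preserving parabolic dilation which take $Q$ to the unit cube centered at $0$. A \emph{$Q$-layer} is a set $\{|t-T(x)|\le1\}$ in this frame, where $T$ has Lipschitz constant at most $1/100$. Let $\|w\|_{Z_Q}$ be the supremum of the $L^2$ norms of $w$ on $Q$-layers, computed in the frame of $Q$. Put
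\begin{align*}
\|w\|_Q&=\|C_{\le\si^2}w\|_{V^2}+\|w\|_{Z_Q},\\
\|w\|_Q^+&=\|w\|_Q+\sup_{K\ge1}K^{2/5}\si\|C_{>K\si^2}w\|_{L^2_{t,x}},
\end{align*}
with $K$ dyadic. By \eqref{mod},
\begin{equation}\label{triv}
\|w\|_Q\les\si\|w\|_{L^2_{t,x}}.
\end{equation}
A finite family $\mathcal F$ of dyadic cubes of arbitrary sizes is \emph{separated} if the cubes $10Q$ are disjoint. We define
\begin{align}
\|u\|_V&=\|u\|_{V^2}+\sup_{\mathcal F\text{ separated}}\Big(\sum_{Q\in\mathcal F}(\|P_Qu\|_Q^+)^2\Big)^{1/2},\notag\\
\|u\|_U&=\|u\|_V+\sup\Big(\sum_j\|(1-\Pi_{\xi_0,\si_j/M})P_{Q_j}u\|_{Q_j}^2\Big)^{1/2}.\label{Unorm}
\end{align}
The last supremum is over $\xi_0\in\R^3$, $M\ge2$ and finite sequences $Q_j\in\cD_{\si_j}$ with $\si_{j+1}\le\si_j/M$ and $\xi_0\in2Q_j^*$. The multipliers in it are supported in the annuli $\si_j/M\le|\xi-\xi_0|\les\si_j$, which have bounded overlap. All these norms are translation invariant, so convolution with an integrable kernel is bounded in them.

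\begin{lem}\label{lem:trace}
Let $T$ have Lipschitz constant at most $1/50$, and let $\Omega=\{t\ge T(x)\}$. Suppose that $\hat f$ and the symbol of a bounded multiplier $P$ are supported in $|\xi|\le10$. Then
\[
\|Sf\|_{L^2(\partial\Omega)}+\|P(1_\Omega Sf)\|_{V^2}\les\|f\|_2.
\]
\end{lem}
\begin{proof}
The kernel of $S(t)\Pi_{0,10}$ decays rapidly in $|x|\ge50|t|$, so the first bound follows from $TT^*$ and Schur's test. Let $g$ have spectrum in $|\xi|\le10$. By the local conservation law for $Sf\,\overline{Sg}$, the increment of $\jb{1_\Omega Sf,Sg}_{L^2_x}$ over $(t_1,t_2]$ is a flux through $\Sigma=\partial\Omega\cap\{t_1<t\le t_2\}$. It is therefore $\les\||Sf|+|\nabla Sf|\|_{L^2(\Sigma)}\|g\|_2$. These norms are square summable over disjoint intervals.
\end{proof}

The lemma and \eqref{mod} give $\|P_Qw\|^+_Q\les\|P_Qw\|_{U^2}$. Checking on atoms, we get $U^2\subset U$.

\begin{lem}\label{lem:V}
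(a) $\|1_Iv\|_V\les\|v\|_V$ for every time interval $I=[t_1,t_2)$.

(b) For $v\in V$ there is a measure $\nu\ge0$ on $\R^3$, of mass $\les\|v\|_V^2$, such that $(\|P_Qv\|_Q^+)^2\le\nu(Q^*)$ for every dyadic cube $Q$.

(c) Let $w$ have spectrum in $2Q$, $Q\in\cD_\si$, and modulation $\les\si^2$. On every bounded subset of $\R^{1+3}$,
\[
|w|^2\le\sum_\gamma c_\gamma\si^31_{\{|x-\gamma(t)|\le C/\si\}},\qquad c_\gamma\ge0,\quad\sum_\gamma c_\gamma\les\|w\|_{Z_Q}^2,
\]
with Lipschitz curves satisfying $|\dot\gamma-\xi_Q|\le100\si$.
\end{lem}
\begin{proof}
(a) This is clear for the $V^2$ and $Z_Q$ norms. In the frame of $Q$, split $P_Qv$ into $w_1=C_{\le1}P_Qv$ and $w_K=C_KP_Qv$, $K\ge2$, and let $\|P_Qv\|_Q^+=1$. Then $1_Iw_1$ is bounded in $V^2$. For $K\ge2$ we have $\|w_K\|_{L^2}\les K^{-2/5}$ and $\|w_K\|_{V^2}\les K^{1/10}$, so
\[
\|C_{\le1}1_Iw_K\|_{V^2}\les K^{-2/5},\qquad\|C_{>\la}1_Iw_K\|_{L^2}\les\min(K^{-2/5},\la^{-1/2}K^{1/10}).
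\]
Now sum in $K$.

(b) By weak compactness it suffices to treat finitely many cubes. Each $10Q$ lies in a cube $R(Q)\subset Q^*$ from one of finitely many shifted dyadic grids. Fix a grid, and let $a_R$ be the largest $(\|P_Qv\|^+_Q)^2$ with $R(Q)=R$. The sum of the $a_R$ over any disjoint family is at most $\|v\|_V^2$. Go through the $R$ in order of increasing size, adding to $R$ just enough mass to make $\nu(R)\ge a_R$. By induction, the total mass is a sum of $a_R$ over a disjoint family.

(c) Work in the frame of $Q$. For $z\in\Z^4$ let $a_z$ be the supremum of $|w|^2$ on $z+[0,1]^4$. Order $\Z^4$ by $(t,x)\preceq(t',x')$ if $|x'-x|\le100(t'-t)$. An antichain lies on the graph of a function $T(x)$ with Lipschitz constant $1/100$. Since $w$ is band limited, $a_z\les\int|w(z+z')|^2\jb{z'}^{-5}dz'$, so every antichain has weight $\les\|w\|_{Z_Q}^2$. Dilworth's theorem \cite{Di} says that a finite ordered set is covered by as many chains as there are elements in a largest antichain. Replacing each point by incomparable copies gives its weighted form. Thus on a finite set $a\le\sum c_\gamma1_\gamma$, with chains $\gamma$ and $\sum c_\gamma\les\|w\|_{Z_Q}^2$. Each chain lies on a curve of speed at most $100$.
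\end{proof}

We use (c) only to bound integrals of nonnegative functions, so the restriction to bounded sets is harmless.

\subsection{Proof of Theorem \ref{thm1}(a)}
Let $\cI^\pm G=\int_{\mp\infty}^tS(t-s)G(s)ds$, so that the adjoint of $\cI^\pm$ is $-\cI^\mp$. Dualizing the three terms of the norm gives $\|P_Qu\|^+_Q\sim\sup|\int u\bar G|$, over a class of functions $G\in L^1L^2$ with spectrum in $2Q$, which we call \emph{$Q$-sources}.

For the $V^2$ term, $\cI^\pm G$ is $C_{\le\si^2}P_Q$ applied to a $U^2$ atom. For the high modulation term, $G=K^{2/5}\si C_{>K\si^2}P_Qg$ with $\|g\|_{L^2}\le1$. In both cases $\|\cI^\pm G\|_{U^2}\les1$, by \eqref{mod}. The remaining sources are, in the frame of $Q$, of the form $G=P_Qg$, where $\|g\|_{L^2}\le1$ and $g$ has compact support in a $Q$-layer.

\smallskip
{\bf Step 1: one source and smaller cubes.} Let $G$ be a $Q$-source and $w=\cI^\pm G$. We claim that
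\begin{equation}\label{one}
\|w\|_{V^2}^2+\sum_{R\in\mathcal F}(\|P_Rw\|_R^+)^2\les1
\end{equation}
for every separated family $\mathcal F$ of cubes no larger than $Q$. Since $U^2\subset V$, we only need to treat $G=P_Qg$, and by symmetry only $\cI^+$. We work in the frame of $Q$.

By Lemma \ref{lem:trace} and duality, $\|\int_IS(-s)G\,ds\|_2\les\|1_Ig\|_{L^2}$. Hence $\|w\|_{V^2}\les1$, and $f=\int_\R S(-s)G\,ds$ is bounded in $L^2$. With $\Omega=\{t\ge T(x)\}$ we have
\begin{equation}\label{struct}
w=1_\Omega Sf+E,\qquad\|E\|_{L^2_{t,x}}\les1.
\end{equation}
Indeed, the kernel of $g\mapsto E$ is that of $S(t-s)P_Q$ multiplied by $1_{t>s}-1_\Omega(t,x)$. If $(s,x')$ is in the layer and this factor is not zero, then $|t-s|\le1+|x-x'|/100$. In that region the kernel decays rapidly.

Let $R\in\cD_s$, $s\le1$, with $2R\cap2Q\ne\emptyset$. Let $\tilde P_R$ be a smooth cutoff to $3R$ with $P_R\tilde P_R=P_R$. Then
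\[
P_Rw=P_R(1_\Omega S\tilde P_Rf)+E_R,\qquad E_R=P_R\big([\tilde P_R,1_\Omega]Sf+E\big).
\]
Since $|\xi_R|\le4$, Lemma \ref{lem:trace} applies to $\Omega$ in the frame of $R$. So the first term is $O(\|\tilde P_Rf\|_2)$ in $V^2$ and in $\|\cdot\|^+_R$, and this is square summable over $\mathcal F$.

The kernel of $\tilde P_R$ is $s^3\varphi(sy)e^{i\xi_R\cdot y}$ with a fixed Schwartz function $\varphi$. Bessel's inequality for the lattice of centers $\xi_R$ gives
\begin{multline*}
\sum_{R\in\cD_s}\|[\tilde P_R,1_\Omega]Sf\|_{L^2}^2\\
\les\int s^3\jb{sy}^{-10}\int|1_\Omega(t,x+y)-1_\Omega(t,x)|\,|Sf|^2dxdt\,dy\les s^{-1},
\end{multline*}
because the inner integral is $O(|y|)$ by Lemma \ref{lem:trace}. Thus $\sum_{\cD_s}s^2\|E_R\|_{L^2}^2\les s$. The $V^2$ bounds and \eqref{mod} also give $\sum_{\cD_s}\|C_{>\la}E_R\|^2_{L^2}\les\la^{-1}$. Together with \eqref{triv}, these imply
\[
\sum_{R\in\cD_s}(\|E_R\|_R^+)^2\les s+\sum_K\min(K^{4/5}s,K^{-1/5})\les s^{1/5}.
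\]
Summing over $s\le1$ proves \eqref{one}.

\smallskip
{\bf Step 2: two families.} Let $G=\sum_{\mathcal F}a_QG_Q$ and $G'=\sum_{\mathcal F'}b_RG'_R$ be sums of sources over separated families. In $\int\cI^\pm G\,\overline{G'}$ only pairs with $2Q\cap2R\neq\emptyset$ occur. A given $R$ is paired with at most one $Q$ of equal or larger size. By \eqref{one} and Cauchy--Schwarz, these pairs contribute $\les\|a\|_{\ell^2}\|b\|_{\ell^2}$. The other pairs are handled by taking the adjoint. The $V^2$ norm of $\cI^\pm G$ is bounded by orthogonality. Hence
\begin{equation}\label{two}
\|\cI^\pm G\|_V\les\|a\|_{\ell^2}.
\end{equation}

{\bf Step 3: annuli.} We show that \eqref{two} holds with $U$ in place of $V$. Fix $\xi_0,M,Q_j$ as in \eqref{Unorm}. If $\xi_0\notin10Q$, then $2Q$ meets $O(1)$ of the annuli. For such $Q$ we apply \eqref{two}, for each $j$, to the subfamily which meets the $j$th annulus.

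At most one $Q\in\mathcal F$ remains. We may assume that it is the unit cube and that \eqref{struct} holds. Only indices with $\si_j\les M$ contribute. Among them $O(1)$ have $\si_j\ge M^{-1}$, and these are covered by \eqref{two}. For the others, let $m_j$ be a smooth cutoff to a slightly enlarged $j$th annulus. As in Step 1,
\[
\|[m_j(D),1_\Omega]Sf\|_{L^2}\les\int|\check m_j(y)||y|^{1/2}dy\les(M/\si_j)^{1/2}.
\]
By Lemma \ref{lem:trace} and \eqref{triv}, the $j$th term is $\les\|m_j(D)f\|_2+(M\si_j)^{1/2}$, which is square summable.

\smallskip
{\bf Step 4: duality.} Each of the three parts of $\|u\|_U$ is comparable to a supremum of pairings $|\int u\bar G|$, and in each case $\|\cI^\pm G\|_V\les1$. For the $V^2$ part this is the embedding $U^2\subset V$, and for the second part it is \eqref{two}. For the annular part it is the dual form of $U^2\subset U$ and Step 3. If $u=\int_0^tS(t-s)F\,ds$ and $F$ has compact support in time, then
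\[
\int u\bar G=-\int_{t>0}F\,\overline{\cI^-G}-\int_{t<0}F\,\overline{\cI^+G}.
\]
Lemma \ref{lem:V}(a) now gives the estimate. General $F$ are obtained by truncation in time. \qed

\section{Trilinear estimates for general waves}

In this section we prove Theorem \ref{thm1}(b).

\subsection{A restriction estimate with small curvature}
For a bounded piece $S_j$ of a smooth hypersurface in $\R^4$, let $E_j$ be its Fourier extension operator and $\mathbf n_j$ its unit normal. We consider triples such that, for every choice of one point on each surface,
\begin{equation}\label{hyp}
|\mathbf n_0\wedge\mathbf n_1\wedge\mathbf n_2|\ges1,\qquad|\mathrm{II}_j(\mathbf e,\mathbf e)|\ges\kappa\quad(j=0,1,2).
\end{equation}
Here $\mathbf e$ is a unit vector orthogonal to the three normals, $\mathrm{II}_j$ is the second fundamental form, and $0<\kappa\le1$. We quote two theorems on the inequality
\begin{equation}\label{restr}
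\Big\|\prod_jE_jf_j\Big\|_{L^q(\R^4)}\le A\prod_j\|f_j\|_2.
\end{equation}
Bejenaru \cite{Be} proved it for $q>14/15$, for every fixed triple satisfying \eqref{hyp}. Tao \cite{Tao} proved it for $q>2/3$, for four transversal hypersurfaces with no curvature assumption. His constant depends only on $q$, the transversality, and bounds for the diameters and finitely many derivatives.

\begin{lem}\label{lem:restr}
There is $q<1$ such that \eqref{restr} holds with $A\les\kappa^{-\e}$, uniformly over triples which satisfy \eqref{hyp} and have bounded diameters and derivatives. The product of any two of the factors obeys the same bound in $L^s$, where $1/s=1/q-1/2$. Both estimates hold for Hilbert space valued $f_j$.
\end{lem}
\begin{proof}
The last assertion follows from Khintchine's inequality.

We first show how to drop a factor. Suppose that $F$ is band limited and $\|F\,Ef\|_q\le A\|f\|_2$ for all $f$, where $q\le1$. Foliate a small ball by translates of the surface. A function $g$ with Fourier support in this ball then satisfies $|g|\les(\int|Ef_\la|^2d\la)^{1/2}$, with $\int\|f_\la\|_2^2d\la\les\|g\|_2^2$. Hence $\|Fg\|_q\les A\|g\|_2$. Take $|g|$ to be a sum of unit bumps with arbitrary nonnegative $\ell^2$ coefficients. This bounds the $\ell^s$ sum of the $L^q$ norms of $F$ on unit cubes. As $F$ is band limited, $\|F\|_s\les A$.

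Thus the bilinear assertion follows from the trilinear one. Also, adding a transversal hyperplane and using Tao's theorem, we get \eqref{restr} for our triples with $A\les1$, for every $q>1$. By H\"older's inequality it remains to prove $A\les\kappa^{-C}$ for $q=19/20$.

Consider the model surfaces $\Xi_j=\Xi_3^2+g_j$, $j=0,1,2$, where $g_j$ is a function of the other three coordinates on a small fixed ball. We claim that, on the ball of half the radius, $A$ is uniformly bounded for $g$ in some $C^m$ neighborhood of $0$. If not, then for every large $m$ we can choose $g^{(m)}$, as small as we like in $C^m$, with $A\ge2^{m^2}$. Cut off $g^{(m)}$, and shrink the surfaces by $2^{-m}$ in $\Xi_3$ and by $4^{-m}$ in the other coordinates. Then translate each one by $2^{-m}$ in one of its flat directions. The resulting perturbations have disjoint supports, and their sum is smooth and small. Bejenaru's theorem for this single triple gives $A\le2^{Cm}$ for $g^{(m)}$, a contradiction.

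Now take one point on each $S_j$. After translations and a bounded linear change of variables, the surfaces near these points are
\[
\Xi_j=\kappa_j\Xi_3^2+O\big(|(\Xi_0,\Xi_1,\Xi_2)||\Xi|+|\Xi_3|^3\big),\qquad\kappa\les|\kappa_j|\les1.
\]
Substitute $\Xi_3=s\tilde\Xi_3$ and $\Xi_j=\kappa_js^2\tilde\Xi_j$, where $s=c\kappa$. This produces model surfaces with $\|g\|_{C^m}\les c$. So $A\les\kappa^{-C}$ on pieces of diameter $c'\kappa^3$, and there are $O(\kappa^{-C})$ such pieces.
\end{proof}

\subsection{Cells}
Fix $(\xi_0,\eta_0)$ with $|\ze_0|\sim\mu$, and let $k_0,\vt,\rho$ be given by \eqref{coord} at this point. For $r>0$ put
\[
w=\min(\mu,r,\mu r),\quad\tau_0=\min(\mu^2,rw),\quad\ell=\frac{\tau_0}\mu,\quad\kappa=\min\Big(\frac{w^2}{\tau_0},\frac w{\mu r}\Big).
\]
Assume $\rho\le r$, $|\vt|\le|\ze_0|/4$ and $|\vt|\les\ell$. Let $B$ be a centered box with sides $c\ell,cw,cw$ and first axis along $\ze_0$, where $c$ is small. We call $p=(\xi_0+B)\times(\eta_0+B)$ a \emph{cell} of scale $r$.

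The boxes of $v,u,N$ are $\xi_0+B$, $\eta_0+B$ and $\ze_0+2B$. We put $\vol=\ell w^2$ for $u,v$, and $\vol=\ell w^2\tau_0/(rw)$ for $N$. For $b<2<a$, let $[\,\cdot\,]_p$ be the $V^a$ norm in which the $L^2$ norm is replaced by
\[
\vol^{1/2-1/b}\|\hat f\|_{L^b(\text{box})}.
\]
We fix $b$ by $1/b=1-q/2$, with $q$ from Lemma \ref{lem:restr}. We take $2<a<\min(b',5/2)$ with $1-2/a\le\e$, and will move $a$ closer to $2$ in Lemma \ref{lem:sum}.

\begin{lem}\label{lem:cell}
Let $N,u,v$ have spectra in their boxes.

(a) If $\rho\sim r$, and $||\ze|-k_0\cdot\ze|\les\tau_0$ on the spectrum of $N$, then
\[
\|Nuv\|_{L^1_{t,x}}\les\kappa^{-\e}\Big(\frac w{\mu r}\Big)^{1/2}[N]_p[u]_p[v]_p.
\]

(b) Let $\tau_0=rw$ and $\la\ges\tau_0$. If $C_{>\la}$ is applied to one factor on the left, then the same bound holds for all $\rho\le r$, with an additional factor $(\tau_0/\la)^\delta$.
\end{lem}
The condition on the spectrum of $N$ is automatic when $\tau_0=rw$.

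\begin{proof}
Choose the first axis along $\ze_0$ and the second along $k_\perp$. Make the Galilean transformation with velocity $k_0$, and measure $(\tau,\xi_1,\xi_2,\xi_3)$ in the units $(\tau_0,\ell,w,w)$. Divide the Schr\"odinger symbol by $\tau_0$, and the wave symbol $\tau+|\ze|-k_0\cdot\ze$ by $rw$. The resulting functions have bounded derivatives. Up to $O(c)$ their gradients are
\[
\Big(1,\pm\frac{|\ze_0|}{2\mu},0,0\Big),\qquad\Big(\frac{\tau_0}{rw},-\frac{\tau_0}{rw}\frac\vt\mu,-\frac\rho r,0\Big).
\]
On unit vectors near $(0,0,0,1)$ their Hessians are $\ges w^2/\tau_0$ and $\ges w/(\mu r)$, respectively. Hence \eqref{hyp} holds in case (a). In case (b) it holds for any two of the surfaces together with a small spherical cap with normal near $(0,0,1,0)$.

In the new variables a free solution is $\vol^{1/2}Eg$, with $\|g\|_b\sim\vol^{1/2-1/b}\|\hat f\|_b$. The Jacobian and the three factors $\vol^{1/2}$ combine to $(w/\mu r)^{1/2}$.

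Consider step solutions with fixed partitions. Each is pointwise dominated by the square function of its free pieces. In case (a), Lemma \ref{lem:restr} shows that the product maps $(\ell^2L^2)^3$ to $L^q$ with norm $\les\kappa^{-\e}$. In case (b), the bilinear estimate, \eqref{mod} and H\"older's inequality give the norm $\kappa^{-\e}(\tau_0/\la)^{1/2}$. In both cases the product maps $(\ell^\infty L^1)^3$ to $L^\infty$. The multilinear Riesz--Thorin theorem, which allows target exponents below $1$ (see \cite{CZ}), gives $(\ell^{b'}L^b)^3\to L^1$. We conclude by $V^a\subset U^{b'}$.
\end{proof}

\subsection{The degenerate region}
Let $\bar\mu=\max(1,\mu)$, $r(\xi,\eta)=(\rho^2+\bar\mu|\vt|)^{1/2}$ and
\[
\mathcal R_\mu=\{(\xi,\eta):\mu\le|\ze|<2\mu,\ 0<r^2\le\mu\bar\mu/10\}.
\]
To each point of $\mathcal R_\mu$ we attach the cell of scale $r(\xi,\eta)$. It has
\[
w=r\mu/\bar\mu,\qquad\ell=r^2/\bar\mu,\qquad\tau_0=rw,\qquad\kappa=\min(\mu,\mu^{-1}).
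\]
On this cell $\om$, $\rho$ and $\vt$ vary by $O(cr/\bar\mu)$, $O(cr)$ and $O(c\ell)$. Therefore cells which intersect have comparable boxes. The Whitney construction for slowly varying metrics \cite[\S1.4]{Ho} gives a boundedly overlapping cover of $\mathcal R_\mu$ by cells $p$, of scales $r_p$, and an adapted smooth partition of unity.

Let $\La_p$ be the corresponding part of $\La$. Expanding its symbol in a Fourier series, we write $\La_p$ as an absolutely convergent sum of forms $\La$ applied to translates of the restrictions to the boxes. On each cell, either $\rho\sim r_p$ or $|\ze||\vt|\sim\tau_0$. In the second case one factor has modulation $\ges\tau_0$. So Lemma \ref{lem:cell} gives, in both cases,
\begin{equation}\label{cellest}
|\La_p(N,u,v)|\les\kappa^{-\e}\bar\mu^{-1/2}[N]_p[u]_p[v]_p.
\end{equation}

\begin{lem}\label{lem:sum}
Let $a$ be close enough to $2$, and let $N,u,v$ have norm at most $1$ in $V^2$. Then $\sum_p[N]_p[u]_p[v]_p\les\kappa^{-2\e}$. If $\mu\ll1$, each of the three sequences has $\ell^a$ norm $\les\mu^{-1}$.
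\end{lem}
\begin{proof}
Consider a family of boxes $B$ with bounded overlap at each dyadic value of the volume. As in \cite{BV}, for $\|g\|_2=1$ we have
\begin{equation}\label{BV}
\sum_B\big(|B|^{1/2-1/b}\|g\|_{L^b(B)}\big)^a\les1.
\end{equation}
To see this, split $g$ at the height $|B|^{-1/2}$. The two contributions are bounded by
\[
\Big(\sum_{\vol\in2^\Z}\vol^{b/2-1}\int_{|g|\ges\vol^{-1/2}}|g|^b\Big)^{a/b}\quad\text{and}\quad\sum_{\vol\in2^\Z}\vol^{a/2-1}\int_{|g|\les\vol^{-1/2}}|g|^a,
\]
and both are $O(1)$. Applying \eqref{BV} to $U^a$ atoms, we find that $[\,\cdot\,]_p\in\ell^a$ for $V^2$ functions, whenever the boxes have bounded overlap at each scale.

By \eqref{coord}, $\xi$ and $\eta$ equal $(1+\vt\pm|\ze|/2)\om+k_\perp$. At scale $r$, the point $\xi$ determines $\om$ up to $O(r/\bar\mu)$ and $|\ze|$ up to $O(\ell)$. So the $\xi$-boxes have bounded overlap at each scale. The same is true of the $\eta$-boxes, unless $\mu\sim1$. Given $\ze$, the point $k$ lies in a set of volume $O(\ell r^2)$, so the $\ze$-boxes have overlap $O(1+\mu^{-2})$. H\"older's inequality, with $[N]_p$ in $\ell^{a/(a-2)}$, proves the lemma unless $\mu\sim1$.

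For $\mu\sim1$ we have $[N]_p,[v]_p\in\ell^a$. It suffices to show that the analogue of \eqref{BV} holds for the $\eta$-boxes with some finite exponent independent of $a$. Let $\phi_p$ be the $L^2$ normalized characteristic function of the $\eta$-box, which has size $r_p^2\times r_p\times r_p$. If $r_{p'}\le r_p$ and the first axes make an angle $\theta$, then
\[
\jb{\phi_p,\phi_{p'}}\les\min\big((r_{p'}/r_p)^2,\ r_{p'}/\theta\big).
\]
Hence, for any two cells, $\jb{\phi_p,\phi_{p'}}\ge t$ forces $t\les r_{p'}/r_p\les t^{-1}$ and $\theta\les r_p/t$. Since $|\ze|=2(1+\vt-\eta\cdot\om)$, the $\ze$-box of $p'$ then lies in a set of volume $O(t^{-C}r_p^4)$ determined by $p$. There are $O(t^{-C})$ such $p'$. Thus $\sup_p\sum_{p'}\jb{\phi_p,\phi_{p'}}^s\les1$ for some finite $s$. By $TT^*$ and Young's inequality, $\|\jb{|g|,\phi_p}\|_{\ell^{2s}}\les\|g\|_2$. Interpolating the $L^b$ norm between $L^1$ and $L^2$ finishes the proof.
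\end{proof}

\subsection{Proof of Theorem \ref{thm1}(b)}\label{sec34}
Fix dyadic constants $c_0\ll c_1\ll1$, and let $\si=c_0\mu$. Let $\|u\|_V,\|v\|_V\le1$, with measures $\nu,\nu'$ from Lemma \ref{lem:V}(b). The form $\La(N_\mu,u,v)$ is a sum of terms $\La(N_\mu,P_Qu,P_{Q'}v)$, over pairs $P=(Q,Q')$ in $\cD_\si$ at distance $\sim\mu$. Put
\[
c_P=\nu(Q^*)^{1/2}\nu'(Q'^*)^{1/2},\qquad k_P=(\xi_Q+\xi_{Q'})/2.
\]
Then $\sum_Pc_P\les1$, so it suffices to bound each term with a factor $c_P$. We take $\|N_\mu\|_{V^2}=1$.

\smallskip
{\bf Step 1: high modulations.} For $K\ge2$ we have
\begin{equation}\label{K}
\begin{split}
\|C_{K\si^2}P_Qu\|_{L^2_{t,x}}&\les K^{-2/5}\mu^{-1}\nu(Q^*)^{1/2},\\
\|C_{\le K\si^2}P_Qu\|_{V^2}&\les K^{1/10}\nu(Q^*)^{1/2},
\end{split}
\end{equation}
and likewise for $v$. The $L^4_{t,x}$ Strichartz estimates cost $\mu^{1/2}$ for $N_\mu$, and $\mu^{1/4}$ for a Schr\"odinger wave with spectrum in $2Q$. So the part in which the larger Schr\"odinger modulation is $K\si^2$ is $\les K^{-3/10}\mu^{-1/4}c_P$. This is summable in $K$, and we are left with $\La(N_\mu,u_Q,v_{Q'})$.

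For $C_\la N_\mu$ with $\la>\si^2$, only the set $|k_P\cdot\om-1|\les\la/\mu$ matters, and it has measure $\les\mu^2\la$. By Bernstein's inequality this part of $N$ is $O(\la^{-1/2}(\mu^2\la)^{1/6})$ in $L^2_tL^3_x$. Placing $u_Q,v_{Q'}$ in $L^4_tL^3_x$ and summing in $\la$, we get $\mu^{-1/3}c_P$.

In what remains, $|\vt|\les c_0^2\mu$, and we may restrict $N$ to
\[
A_P=\{\mu\le|\ze|<2\mu,\ |k_P\cdot\om-1|\le10\si\}.
\]

{\bf Step 2: transversal pairs,} those with $|k_P|>1+c_1\mu$. Put $d=|k_P|^2-1\ges\mu\bar\mu$. For $\ze\in A_P$ we have $\rho^2\sim d$. We use cells of scale $r=\rho$, for which
\[
w\sim\mu\min(1,d^{1/2}),\qquad\ell\sim\mu,\qquad\kappa\sim\min(d,d^{-1/2}),
\]
and $\vol\sim\mu^4/|k_P|$ for the wave. The directions in $A_P$ are covered by $O(1)$ caps of radius $\ll w/\mu$. For each cap, $2Q$ and $2Q'$ are covered by $O(\kappa^{-1})$ boxes, and each box interacts with $O(1)$ others. Lemma \ref{lem:cell}(a), \eqref{BV} and H\"older's inequality give
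\begin{equation}\label{transv}
|\La(N,u_Q,v_{Q'})|\les\kappa^{-2\e}\jb d^{-1/4}\beta^\delta c_P\|N\|_{V^2},
\end{equation}
whenever $N$ has spectrum in a subset of $A_P$ of measure $\les\beta\mu^4/|k_P|$. The case $\beta=1$ suffices here.

\smallskip
{\bf Step 3: degenerate pairs,} those with $|k_P|\le1+c_1\mu$. Now $\rho^2=|k|^2-(1+\vt)^2\les c_1\mu\bar\mu$, so up to a null set only $\mathcal R_\mu$ contributes. By \eqref{cellest} and Lemma \ref{lem:sum} the term is $\les\kappa^{-3\e}\bar\mu^{-1/2}c_P$. \qed

\section{Trilinear estimates for free waves}

In this section we prove Theorem \ref{thm1}(c). By part (b), we only need to consider frequencies $\mu\le\mu_0$, where $\mu_0$ is a small constant. A \emph{sector of width $\beta$} about an axis is the set of $\ze$ whose azimuth about that axis lies in an arc of length $\beta$.

\subsection{Two auxiliary estimates}

\begin{lem}\label{lem:bil}
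Let $h=h_\mu$, and let $v$ have spectrum within $O(\mu)$ of a point $k$. Suppose that, for every $\xi$ within $O(\mu)$ of $k$, the spectrum of $h$ lies in a sector of width $\les\beta$ about $\xi$. Then
\[
\|(Wh)v\|_{L^2_{t,x}}\les\mu(\beta/\jb k)^{1/4}\|h\|_2\|v\|_{V^2}.
\]
\end{lem}
\begin{proof}
Use polar coordinates about $\xi$. Integrating first in the polar angle if $|\xi|\ge1/2$, and first in $|\ze|$ otherwise, we find
\[
\int_{\operatorname{supp}\hat h}\delta\big(\tau-|\ze|-|\xi-\ze|^2/2\big)d\ze\les\mu^2\beta/\jb k.
\]
So the estimate holds for free $v$, and hence on $U^2$, with the constant $\mu(\beta/\jb k)^{1/2}$. By \eqref{steps}, it now suffices to prove the bound $\mu M^{1/4}$ for a step solution $v$ with $M$ steps and $\|v\|_{L^\infty L^2}\le1$.

For $g\in L^2_{t,x}$ put $H_I=\int_IW(-t)(\bar vg)_\mu dt$, with a smooth frequency cutoff. The free estimate and the dispersive bound $\mu^2/|t|$ give
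\[
|\jb{H_I,H_{I'}}|\les\mu^2a_{II'}\|1_Ig\|_2\|1_{I'}g\|_2,\qquad a_{II'}^2=\min\Big(1,\iint_{I\times I'}\frac{dtds}{|t-s|^2}\Big).
\]
For fixed $I$, the sum of $a_{II'}^2$ over $|I'|\ge|I|$ is $O(1)$. Thus $(a_{II'})$ has Hilbert--Schmidt norm $O(M^{1/2})$, and $\|\sum H_I\|_2\les\mu M^{1/4}\|g\|_2$.
\end{proof}

In the next lemma $z=(t,x_1,y)$ has dual variable $\Xi=(\tau,\ze_1,\ze')$, and $\nabla'$ is the gradient in the last two variables.

\begin{lem}\label{lem:long}
Let $h_\pm$ be real functions on $\R^3$ with bounded derivatives of all positive orders, $\pm\partial_1h_\pm\sim1$ and $|\nabla'h_\pm|\le c\ll1$. Let $L\gg1$, and let $m(\Xi)$ have support of bounded diameter and satisfy $|\partial^\alpha m|\les L^{|\alpha|/2}$. On a fixed neighborhood of this support, let $\phi$ be real with bounded derivatives, $|\nabla'\phi|\sim1$ and $\nabla'^2\phi\ges I$. For a fixed $\chi_1\in C_c^\infty(\R\setminus0)$ put
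\[
\widehat\cK(\Xi)=m(\Xi)\int\chi_1(s/L)e^{-is\phi(\Xi)}ds.
\]
Let $v_1,v_2$ and $u_1,u_2$ have norm at most $1$ in the $U^2$ spaces of $e^{-ith_+(D)}$ and $e^{-ith_-(D)}$, respectively, with spectra of bounded diameter and modulations $\les L$. Then
\[
|\jb{\cK*(v_1\bar u_1),v_2\bar u_2}|\les L^{-2/5}.
\]
\end{lem}
\begin{proof}
For a space-time cube $B$ of side $L$, let $\psi_B$ be a real Schwartz function adapted to $B$, with $\psi_B\sim1$ on $2B$ and Fourier support in $|\Xi|\le1/L$.

\smallskip
{\bf Step 1: free solutions.} Let the four functions be free solutions with data of norm $1$. We claim that
\begin{equation}\label{free4}
|\jb{\cK*(\psi_Bv_1\bar u_1),\psi_{B'}v_2\bar u_2}|\les\vr:=L^{-1/2}.
\end{equation}
The proof is unchanged if any of the functions is multiplied by a plane wave, since this only translates its characteristic surface.

Decompose $\widehat\cK$ and the four solutions into pieces with Fourier support in balls of radius $\vr$. The pieces of $\widehat\cK$ on which $|\phi|\gg\vr$ are $O(L^{-100})$, and we discard them. For the piece $\cK_\Xi$ centered at $\Xi$, integration by parts gives
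\[
|\cK_\Xi(z)|\les\vr^4\int_{|s|\sim L}\jb{\vr(z-s\nabla\phi(\Xi))}^{-100}ds.
\]
Apply Cauchy--Schwarz, grouping $v_1$ with $u_2$ and $u_1$ with $v_2$. Given $\Xi$ and pieces $\tilde v,\tilde u$ of $v_1,u_2$, the other two pieces are determined up to $O(1)$ choices. By symmetry it suffices to prove
\begin{equation}\label{swap}
\sum_\Xi\iint|\cK_\Xi(z-z')|\,|\psi_B\tilde v^2|(z')\,|\psi_{B'}\tilde u^2|(z)\,dzdz'\les\vr
\end{equation}
for normalized $\tilde v,\tilde u$, where $\Xi$ runs over the centers compatible with them.

Let $S_\pm=\{\tau=-h_\pm\}$, and let $\Xi_\pm\in S_\pm$ be the centers of $\tilde v,\tilde u$. The compatible $\Xi$ satisfy, up to $O(\vr)$,
\[
\Xi_+-\Xi\in S_-,\qquad\Xi_-+\Xi\in S_+,\qquad\phi(\Xi)=0.
\]
The first two conditions express $(\tau,\ze_1)$ as a function of $\ze'$ with gradient $O(c)$. So the three conditions define a curve. Up to $O(c)$, its unit tangent $\mathbf e$ lies in the $\ze'$-plane and is orthogonal to $\nabla'\phi$.

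Let $\mathbf n_\pm=(1,\nabla h_\pm)$ be the normals at $\Xi_\pm$, and let $\pi$ be the projection onto the $y$-plane along their span. Then $\mathbf p=\pi\nabla\phi$ equals $\nabla'\phi+O(c)$ in $C^1$. Since $\nabla'^2\phi\ges I$, we have $|\mathbf p|\sim1$ and $|\mathbf p\wedge\partial_{\mathbf e}\mathbf p|\sim1$. Hence only $O(1)$ compatible centers have the direction of $\mathbf p(\Xi)$ in a given arc of length $\vr$.

The kernel bound for frequency $\vr$-balls shows that $|\psi_B\tilde v^2|$ is dominated by an average of functions $\vr^3\jb{\vr\dist(z',l)}^{-100}$, over lines $l$ parallel to $\mathbf n_+$. The same holds for $\tilde u$ with $\mathbf n_-$. For one pair of lines there is $y_0\in\R^2$ such that the double integral in \eqref{swap} is
\[
\les\vr^2\int_{|s|\sim L}\jb{\vr(y_0-s\mathbf p(\Xi))}^{-4}ds\les\vr\jb{\vr^{-1}\sin\angle(y_0,\mathbf p(\Xi))}^{-2}.
\]
Summing in $\Xi$ gives \eqref{swap}.

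\smallskip
{\bf Step 2: general functions.} Let $\|w\|_*=\int\|\hat w(\la-h_\pm(\xi),\xi)\|_{L^2_\xi}d\la$, so that $w$ is a superposition of modulated free solutions with total norm $\|w\|_*$. Insert a partition of unity $\sum\theta_B=1$ in both products, with $\theta_B$ supported in $2B$. The function $\theta_B\psi_B^{-3}$ has an integrable Fourier transform, uniformly in $B$ and $L$. By \eqref{free4}, the term $(B,B')$ is
\[
\les L^{-1/2}b_{1,B}b_{2,B'},\qquad b_{i,B}=\|\psi_Bv_i\|_*\|\psi_Bu_i\|_*.
\]
The terms with $\dist(B,B')\gg L$ have an additional rapidly decaying factor, by the decay of $\cK$. It remains to show $\|b_{i,B}\|_{\ell^2_B}\les\log^2L$.

Multiplication by $\psi_B$ changes the modulation by $O(1/L)$, so
\[
\|\psi_Bw\|_*\les L^{-1/2}\|\psi_BC_{\le1/L}w\|_{L^2}+\sum_{1/L<\la\les L}\la^{1/2}\|\psi_BC_\la w\|_{L^2}.
\]
By \eqref{mod}, each of these $O(\log L)$ terms is bounded, and all but the first are bounded in $\ell^2_B$. For the product of the first terms we need
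\[
L^{-2}\iint|v(z)|^2|u(z')|^2\jb{(z-z')/L}^{-10}dzdz'\les\|v\|_{U^2}^2\|u\|_{U^2}^2.
\]
It suffices to check this for free solutions. For these, Plancherel in $y$ and the one dimensional bilinear estimate bound
\[
\iint\|v(t,x_1,\cdot)\|_2^2\,\|u(t+t',x_1+x_1',\cdot)\|_2^2\,dtdx_1
\]
uniformly in $(t',x_1')$. Integrate against $\jb{(t',x_1')/L}^{-10}$.
\end{proof}

\subsection{An estimate without loss near the speed of sound}

\begin{lem}\label{lem:sonic}
Let $d$ be sufficiently small, and let $Q,Q'\in\cD_\si$ with $||\xi_Q|-1|\les d$. Let $u,v$ have spectra in $2Q,2Q'$ and modulations $\les\si^2$, and assume
\[
\|u\|_{V^2}+\|u\|_{Z_Q}\le1,\qquad\|v\|_{V^2}+\|v\|_{Z_{Q'}}\le1.
\]
Let $h=h_\mu$ have spectrum in a sector of width $\beta\ge d^\e$ about $\xi_Q$. Suppose that one of the following holds on this spectrum:

(a) $\si=c_0\mu$, $\mu\les d$ and $\angle(\ze,\xi_Q)\sim r:=d^{1/2}$;

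(b) $\si\le c_0\mu$, $d=\mu$ and $\mu^\e r\les\angle(\ze,\xi_Q)\les r:=\si\mu^{-1/2}$.

\noindent Then $|\La(Wh,u,v)|\les\beta^{1/2}\|h\|_2$.
\end{lem}
\begin{proof}
Take the $x_1$-axis along $\xi_Q$, and write $x=(x_1,y)$. We may assume that $2Q'-2Q$ meets the spectrum of $h$. Since $\mu r\les\si$, the tubes of Lemma \ref{lem:V}(c) for $u$ and $v$ have velocity $O(\si)$ in $y$, and relative velocity $\sim\mu$ in $x_1$. In particular $F=v\bar u$ satisfies
\begin{equation}\label{FL2}
\|F\|_{L^2_{t,x}}^2\les\si^2/\mu.
\end{equation}
Let $\bar k$ be the first coordinate of $(\xi_Q+\xi_{Q'})/2$. Let $m$ be a product of smooth cutoffs in $\ze_1$, $|\ze'|$ and the azimuth, adapted to the hypotheses and equal to $1$ on the spectrum of $h$. We have to show
\begin{equation}\label{TT}
\iint\jb{m(D)^2W(t-s)F(s),F(t)}\,dsdt\les\beta.
\end{equation}
Put $T_1=(\mu r\si)^{-1}$ and $R=\mu T_1$, and choose $T_0\sim R/d$ with $T_1/T_0$ an integer. In \eqref{TT} insert
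\[
1=\chi\Big(\frac{t-s}{T_0}\Big)+\sum_{T=2T_0,4T_0,\dots}\chi_1\Big(\frac{t-s}T\Big),\qquad\chi_1=\chi-\chi(2\,\cdot).
\]

{\bf Step 1: short range.} Expand $\chi$ in a Fourier integral. The first term is then at most a constant times
\begin{equation}\label{short}
\sum_I\sup_{\|g\|_2=1}\|nF\|_{L^1(I\times\R^3)}^2,\qquad n=W(t)m(D)g,
\end{equation}
where the $I$ partition $\R$ into intervals of length $T_0$. Partition the $y$-plane into squares $Y$ of side $(\mu r)^{-1}$, and the range of $x_1-\bar kt$ into intervals $B$ of length $R$.

With $\tau=|\ze|$ and the azimuth $\varphi$ we have $d\ze=\tau\,d\tau d\ze_1d\varphi$. Plancherel in $(t,x_1)$ and Cauchy--Schwarz in $\varphi$ give $\sup_y\|n\|^2_{L^2_{t,x_1}}\les\mu\beta$. As $|\ze'|\les\mu r$, Sobolev's inequality on $Y$ gives the same bound in $L^2_{t,x_1}L^\infty(Y)$. This localizes to
\begin{equation}\label{loc}
\sum_B\sup_Y\|n\|^2_{L^2(I\times B;L^\infty(Y))}\les\mu\beta.
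\end{equation}
To see this, assume $0\in I$. Split $m(D)g$ by a band limited partition of unity in $x_1$, at scale $R\gg\mu^{-1}$. To the piece centered at $x_1=b$ apply twice the identity
\[
(x_1-\bar kt-b)W(t)=W(t)\big(x_1-b+t(\om_1(D)-\bar k)\big).
\]
Since $|t(\om_1-\bar k)|\les T_0d\les R$ on $I$, this piece obeys the previous bound with the weight $\jb{(x_1-\bar kt-b)/R}^2$. Schur's test gives \eqref{loc}.

Group the $I$ into intervals $J$ of length $T_1$. By \eqref{loc}, Cauchy--Schwarz in $B$ and Minkowski's inequality, \eqref{short} is
\[
\les\mu\beta\sum_{J,B}\Big(\sum_Y\|F\|_{L^2(J\times B;L^1(Y))}\Big)^2.
\]
Let $M_{J,B,Y}$ and $M'_{J,B,Y}$ be the total weights of the tubes of $u$ and $v$ which meet $J\times B\times Y$. Define $M_{J,B}$, $M'_{J,B}$ in the same way with $\R^2$ in place of $Y$. Transversality in $x_1$ gives
\[
\|F\|^2_{L^2(J\times B;L^1(Y))}\les\mu^{-1}M_{J,B,Y}M'_{J,B,Y}.
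\]
During $J$ a tube meets $O(1)$ squares $Y$. By Cauchy--Schwarz in $Y$, \eqref{short} is therefore $\les\beta\sum_{J,B}M_{J,B}M'_{J,B}$. Since $R=\mu T_1$, a tube of $u$ and a tube of $v$ both meet $J\times B\times\R^2$ for only $O(1)$ pairs $(J,B)$. So \eqref{short} is $O(\beta)$.

\smallskip
{\bf Step 2: long range.} Decompose $m^2$ into $O(|\log d|)$ pieces on which $|\ze'|\sim w=\mu r'$. Let $\ell=\mu$ in case (a) and $\ell=r'^2$ in case (b), and let $\tau_0=\mu\ell$. Pass to the frame with velocity $(\bar k,0,0)$, and measure frequencies in the units $(\tau_0,\ell,w,w)$, preserving the $L^2_x$ norms of $u,v$. Let $\phi$ be $(\tau+|\ze|-\bar k\ze_1)/(r'w)$ in the new variables.

Then $\phi$ has bounded derivatives, $|\nabla'\phi|\sim1$ and $\nabla'^2\phi\ges I$. The Schr\"odinger phases satisfy $\pm\partial_1h_\pm\sim1$ and $|\nabla'h_\pm|\les\si w/\tau_0\les d^{1/2-\e}$ on the spectra, and we extend them to $\R^3$ with these properties. The term with parameters $r',T$ becomes a fixed constant times $\jb{\cK*F,F}$, with $\cK$ of the form in Lemma \ref{lem:long} and
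\[
L=Tr'w\ges d^{-1/2+2\e}.
\]
The modulations are now $\les K:=d^{-2\e}$. By \eqref{FL2}, the region $|\phi|\ge1$ contributes $O(L^{-10})$, and we remove it by a smooth cutoff.

Split the four factors into unit frequency cubes. In each product $v\bar u$, the transverse positions of the two cubes differ by $O(1)$. Moreover, the first coordinate of any one of the four cubes determines the other three up to $O(K)$. In case (a) this is trivial. In case (b) we have $|\vt|\les K\ell$ in the original variables, hence $\xi_1+\eta_1=2+O(K\ell)$, and $\xi_1-\eta_1$ is common to the two products.

For each quadruple of cubes the relevant set of $\Xi$ has bounded diameter. (In case (b), use $\partial_\tau\phi=1$.) So Lemma \ref{lem:long} applies. The $U^2$ norms of the pieces are square summable, and therefore the quadrilinear form, including the modulation cutoffs, has norm $\les K^3L^{-2/5}$ on $U^2$.

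On $U^4$ its norm is $\les Ld^{-C}$. Indeed, $|\widehat\cK|\les L$, each cube belongs to $O(d^{-C})$ quadruples, and the $L^4$ Strichartz estimate in $y$ holds with the constant $d^{-1/4}$. Interpolating, we get the bound $K^3L^{-2/5}(L/d)^\theta$ on $V^2$, for every $\theta>0$. The sum over $L$ and $r'$ is $\les d^{1/10}\le\beta$. This proves \eqref{TT}.
\end{proof}

We now prove Theorem \ref{thm1}(c). Let $\|u\|_U=\|v\|_V=1$. We estimate $\La(Wh,u,v)$; the argument for $\La(Wh,v,u)$ is the same with the roles of $\xi$ and $\eta$ exchanged. We use the pairs $P$ of Section \ref{sec34}, for all $\mu\le\mu_0$.

\subsection{High modulations and transversal pairs}\label{sec43}
For $K\ge2$, let $\jb{h,G_{P,K}}$ be the part of $\La(Wh_\mu,P_Qu,P_{Q'}v)$ in which the larger modulation is $K\si^2$. Let $\jb{h,G_{P,1}}=\La(Wh_\mu,u_Q,v_{Q'})$ if $P$ is transversal, and $G_{P,1}=0$ otherwise. We show that
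\begin{equation}\label{Gsum}
\Big\|\sum_{\mu,P,K}G_{P,K}\Big\|_2\les1.
\end{equation}

The spectrum of $G_{P,K}$ lies in
\[
A_{P,K}=\{\mu\le|\ze|<2\mu,\ |\xi_Q\cdot\om-1|\les K\mu\}.
\]
Suppose that a set $Z$ lies in a sector of width $\les\beta$ about every point within $O(\mu)$ of $\xi_Q$. Then
\begin{equation}\label{G}
\|1_Z\widehat G_{P,K}\|_2\les K^{-3/10}(\beta/\jb{\xi_Q})^\delta c_P.
\end{equation}
For $K\ge2$ this follows from \eqref{K} and Lemma \ref{lem:bil}. For $K=1$ and $d\ges1$ it is \eqref{transv}. For $K=1$ and small $d$, \eqref{transv} gives the factor $d^{-2\e}\beta^\delta$ and Lemma \ref{lem:sonic}(a) gives $\max(\beta,d^\e)^{1/2}$. The smaller of the two is bounded by a positive power of $\beta$.

The terms with $K>\mu^{-1/2}$ are summed by the triangle inequality. For the others, fix $K$ and a dyadic $\la\ge1$. Keep only the pairs with $\la\le|\xi_Q|<2\la$, or with $|\xi_Q|<2$ if $\la=1$. Let $\pi\xi=|\xi|$ if $\la=1$, and $\pi\xi=\xi$ otherwise. If $G_{P,K}\ne0$, then
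\begin{equation}\label{sep}
\dist(\pi Q^*,\pi Q'^*)\sim\mu.
\end{equation}
For $\la=1$ this holds because $|\xi|^2-|\eta|^2=2|\ze|(1+\vt)$ and $|\vt|\les\mu^{1/2}$.

Terms with different $\mu$ are orthogonal. For pairs $P$ and $P_1=(Q_1,Q_1')$ with the same $\mu$, put $\Delta=|\pi\xi_Q-\pi\xi_{Q_1}|$. We claim
\begin{equation}\label{orth}
|\jb{G_{P,K},G_{P_1,K}}|\les K^{-3/5}\la^{-\delta}\min(1,K\la\mu/\Delta)^\delta c_Pc_{P_1}.
\end{equation}
Write $k=\xi_Q$ and $k_1=\xi_{Q_1}$. We may assume that $|k|\ge|k_1|$, that $\Delta\gg K\la\mu$, and that $A_{P_1,K}\ne\emptyset$. Then $|k|^2-1\ges\Delta$. Let $\varphi$ be the azimuth about $k$, measured from the component $k_1^\perp$ of $k_1$ orthogonal to $k$. On $A_{P,K}$,
\[
k_1\cdot\om-1=A+B\cos\varphi+O\big(K\mu(1+B/\Delta)\big),
\]
where $A=k_1\cdot k/|k|^2-1$ and $B=|k_1^\perp|(1-|k|^{-2})^{1/2}$. For both choices of $\pi$ we have $|A|+B\ges\Delta/\la$. Hence $A_{P,K}\cap A_{P_1,K}$ lies in two sectors of width $\les\beta=(K\la\mu/\Delta)^{1/2}$. Moving $k$ by $O(\mu)$ changes the azimuth by $O(\mu\Delta^{-1/2})=O(\beta)$. So \eqref{orth} follows from \eqref{G}.

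Group the pairs according to the $\si$-cubes (or intervals) $J,J'$ which contain $\pi\xi_Q,\pi\xi_{Q'}$. The sum of $c_P$ over one group is $\les(a_Jb_{J'})^{1/2}$, where $a_J=\pi_*\nu(CJ)$ and $b_{J'}=\pi_*\nu'(CJ')$. For two groups we bound $(a_Jb_{J'}a_{J_1}b_{J_1'})^{1/2}$ by
\[
a_Jb_{J'}+a_{J_1}b_{J_1'}\quad\text{if }\Delta\les\mu,\qquad a_Jb_{J_1'}+a_{J_1}b_{J'}\quad\text{if }\Delta\gg\mu.
\]
Using \eqref{sep} in the first case, we find that the sum of \eqref{orth} over $\mu,P,P_1$ is
\begin{multline*}
\les K^{-3/5}\la^{-\delta}\iint\sum_{\mu\les|\pi\xi-\pi\eta|}\min\Big(1,\frac{K\la\mu}{|\pi\xi-\pi\eta|}\Big)^\delta d\nu(\eta)d\nu'(\xi)\\
\les K^{-3/5}\la^{-\delta}\log(2K\la).
\end{multline*}
Taking square roots and summing in $K$ and $\la$ proves \eqref{Gsum}.

\subsection{Degenerate pairs}
Fix $\mu\le\mu_0$, let $h=h_\mu$ have norm $1$, and put $n=Wh$. Let $\La^0$ be the sum of $\La(n,u_Q,v_{Q'})$ over the degenerate pairs. We prove
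\begin{equation}\label{deg}
|\La^0|\les\nu'(\Sigma_\mu)^{1/2}+\mu,\qquad\Sigma_\mu=\{\xi:||\xi|-1|\sim\mu\}.
\end{equation}
The right side is square summable in $\mu$. Together with \eqref{Gsum}, this will complete the proof of Theorem \ref{thm1}.

\smallskip
{\bf Step 1: telescoping.} Let $m\sim\mu^{-\e/2}$ be dyadic, $\si_j=m^{-j}c_0\mu$ and $r_j=\si_j\mu^{-1/2}$. Let $\Theta_Q^j$ be the sharp projection to $\angle(\ze,\xi_Q)\le r_j$. For $j\ge1$ put
\[
\La^j=\sum_{Q,Q'\in\cD_{\si_j}}\La(\Theta_Q^{j+1}n,u_Q,v_{Q'}).
\]
With $C'=C_{\le\si_{j+1}^2}$, the difference $\La^j-\La^{j+1}$ is the sum of the terms
\begin{align}
&\La\big((\Theta_Q^{j+1}-\Theta_Q^{j+2})n,u_Q,v_{Q'}\big),\label{I}\\
&\La(\Theta_Q^{j+2}n,u_Q,v_{Q'})-\La(\Theta_Q^{j+2}n,C'u_Q,C'v_{Q'}),\label{II}\\
&\La\big((\Theta_Q^{j+2}-\Theta_R^{j+2})n,P_Qu_R,v_{R'}\big),\label{III}
\end{align}
over $Q,Q'\in\cD_{\si_j}$ and $R,R'\in\cD_{\si_{j+1}}$. For $j=0$, in \eqref{I} we replace $\Theta_Q^1$ by $1$ and keep only degenerate pairs. This is consistent, because the other pairs contribute nothing once $\Theta_Q^2$ is applied.

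We regard each term as a trilinear form $\Gamma(h,u,v)$ and call it a \emph{piece}. The pieces \eqref{I} and \eqref{II} have level $j$ and cubes $Q,Q'$. The piece \eqref{III} has level $j+1$ and cubes $R,R'$. From now on we denote the cubes of any piece by $Q,Q'$.

A piece of level $j$ involves only frequencies in $\mathcal R_\mu$ with $\rho\les r_j$ and $|\vt|\les r_j^2$. Let $\Psi(\xi)=(2-|\xi|)\xi/|\xi|$, which is a bi-Lipschitz involution near the unit sphere. By \eqref{coord}, these frequencies satisfy
\begin{equation}\label{geom}
\eta=(1-|\ze|/2)\om+O(r_j),\qquad\eta=\Psi(\xi)+O(\si_j),
\end{equation}
and $Q^*,Q'^*\subset\Sigma_\mu$. In particular, each cube belongs to $O(1)$ nonzero pieces.

\smallskip
{\bf Step 2: two bounds for a piece.} The first bound has no loss:
\begin{equation}\label{exact}
|\Gamma(h,u,v)|\les\|h\|_2\|P_Qu\|_Q\|P_{Q'}v\|_{Q'}.
\end{equation}
For \eqref{I} this is Lemma \ref{lem:sonic}(b). The same lemma applies to \eqref{III}, whose multiplier is supported at angles $\sim r_{j+2}$ because $\si_j\ll r_{j+2}$.

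For \eqref{II}, take the $x_1$-axis along $\xi_Q$. The tubes for $Q$ and $Q'$ satisfy $|\dot\gamma_1-1|\sim\mu\gg r_{j+2}^2$. Localize the wave kernel smoothly to $\ze_1\sim\mu$, $|\ze'|\les\mu r_{j+2}$, and integrate by parts in $\ze_1$. Between two points of such a curve it is $O(\mu^3r_{j+2}^2\jb{\mu^2(t-s)}^{-2})$. By $TT^*$,
\[
\int|\Theta_Q^{j+2}n(t,\gamma(t))|^2dt\les\mu r_{j+2}^2\|h\|_2^2=\si_{j+2}^2\|h\|_2^2.
\]
Lemma \ref{lem:V}(c) then gives $\|(\Theta_Q^{j+2}n)w\|_{L^2}\les\si_{j+2}\|h\|_2\|w\|_{Z_Q}$ for $w$ as in that lemma, and likewise for $Q'$. Write \eqref{II} as the sum of the terms with the factors $((1-C')u_Q,v_{Q'})$ and $(C'u_Q,(1-C')v_{Q'})$. For normalized $u,v$, a factor with $1-C'$ is $O(\si_{j+1}^{-1})$ in $L^2$, and $\|C'u_Q\|_{Z_Q}\les m$ by \eqref{triv}. Since $m\si_{j+2}=\si_{j+1}$, we obtain \eqref{exact}.

The second bound, for a piece of level $j$, is
\begin{equation}\label{lossy}
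|\Gamma(h,u,v)|\les\mu^{-1}\sum_p(r_p/r_j)^\delta[Wh]_p[u]_p[v]_p,
\end{equation}
where $p$ runs over the cells with $r_p\les r_j$ which meet $2Q'\times2Q$. For $r_p\ges\mu^\e r_j$ this follows from \eqref{cellest}. Smaller cells occur only in \eqref{II}, and there we use Lemma \ref{lem:cell}(b) with $\la=\si_{j+1}^2$.

A cell with $r_p\les r_j$ has diameter $O(\si_j)$, so it occurs in $O(1)$ pieces of level $j$. In the same way $|\La^j|\les\mu^{-1}\sum_{r_p\les r_j}[n]_p[u]_p[v]_p$, which tends to $0$ by Lemma \ref{lem:sum}. So $\La^0$ is the sum of all the pieces.

\smallskip
{\bf Step 3: removing the other scales.} Let $M=\mu^{-C_0}$, where $C_0$ is a large constant. Let $h_j$ be the part of $h$ on which
\[
M^{-1}\le\mu r_j^2|\hat h|\le M.
\]
Since $M$ is a bounded power of $m$, we have $\sum_j\|h_j\|_2^2\les1$. For each $j$, partition $\R^3$ into cubes $g$ of side $r_j$, and assign a piece of level $j$ to the $g$ which contains $\xi_Q$. To each $g$ attach a point $\xi_g$, to be chosen in Step 4, and put $\Pi_g=\Pi_{\xi_g,\si_j/M}$. We claim that replacing every $\Gamma(h,u,v)$ by $\Gamma(h_j,(1-\Pi_g)u,v)$ changes the sum by $O(\mu)$.

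We estimate the errors by \eqref{lossy}. By Lemma \ref{lem:sum}, the cells with $r_p<M^{-1/4}r_j$ contribute $\les M^{-\delta}\mu^{-4}$ in total. The other cells have $\vol=\mu^2r_p^4\ge M^{-1}\mu^2r_j^4$ and $w\ge M^{-1/4}\mu^{1/2}\si_j$. The set where $\mu r_j^2|\hat h|>M$ has measure $\les M^{-2}\mu^2r_j^4$, and the symbol of $\Pi_g$ lives on a ball of radius $2\si_j/M$. H\"older's inequality therefore gives, for these cells,
\[
[W(h-h_j)]_p+[\Pi_gu]_p\les M^{-\delta}.
\]
The two quantities are also bounded by $[n]_p$ and $[u]_p$, respectively. Take the geometric mean of the two bounds, and use the $\ell^a$ estimates of Lemma \ref{lem:sum} with $a\le5/2$. The total is again $\les M^{-\delta}\mu^{-4}$. The claim follows if $C_0$ is large.

\smallskip
{\bf Step 4: summation.} Let $\tilde g$ be a large fixed dilate of $g$, and let $h_g$ be the part of $h_j$ on which $(1-|\ze|/2)\om\in\tilde g$. Then $\sum_{j,g}\|h_g\|_2^2\les1$. Let $\tilde\nu$ be the image under $\Psi$ of the restriction of $\nu'$ to $\Sigma_\mu$. Put
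\[
E_g(\xi_0)=\sum_{Q\in\cD_{\si_j},\ \xi_Q\in g}\|(1-\Pi_{\xi_0,\si_j/M})P_Qu\|_Q^2,
\]
and choose $\xi_g$ so that $E_g(\xi_g)\tilde\nu(\tilde g)\le\int_{\tilde g}E_g\,d\tilde\nu$. By \eqref{geom}, \eqref{exact} and Cauchy--Schwarz, the sum of the modified pieces is
\[
\les\sum_{j,g}\|h_g\|_2E_g(\xi_g)^{1/2}\tilde\nu(\tilde g)^{1/2}
\les\Big(\int\sum_{j,g:\ \xi_0\in\tilde g}E_g(\xi_0)\,d\tilde\nu(\xi_0)\Big)^{1/2}.
\]
It remains to show that the integrand is bounded. It involves only cubes $Q\in\cD_{\si_j}$ within $O(r_j)$ of $\xi_0$.

If $\xi_0\notin2Q^*$, the term is $\les\nu(Q^*)$, and $Q^*$ lies in the annulus $\si_j\les|\xi-\xi_0|\les r_j$. These annuli have bounded overlap, since $r_j/\si_j$ is a bounded power of $m$. For each $j$ there are $O(1)$ cubes with $\xi_0\in2Q^*$. They split into $O(1)$ sequences in which consecutive sides have ratio at least $M$. Their contribution is $\les\|u\|_U^2$ by \eqref{Unorm}. This proves \eqref{deg}. \qed

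\section{Scattering for the Zakharov system}\label{sec5}

In this section we prove Theorem \ref{thm2}.

\subsection{Contraction in $\mathcal H^{1/2}$}
Replace $(u,n)$ by suitable constant multiples of $(\bar u,-n)(2t/\alpha^2,2x/\alpha)$, and put $N=n+iD^{-1}\dot n$. Then \eqref{Zak} becomes
\begin{equation}\label{Zak1}
(i\partial_t+\tfrac12\Delta)u=(\re N)u,\qquad(i\partial_t-D)N=D|u|^2,
\end{equation}
with data $(f,h)\in H^{1/2}\times L^2$. We write $N=Wh+N'$. Let $u=\sum_{\la\ge1}u_\la$ be a smooth inhomogeneous dyadic decomposition, and put
\[
\|u\|_X^2=\sum_{\la\ge1}\la\|u_\la\|_U^2,\qquad\|N'\|_Y=\sup_\mu\max(\mu^{-2/3},\mu^{1/4})\|N'_\mu\|_{V^2}.
\]

\begin{lem}\label{lem:nl}
We have
\begin{align*}
\Big\|\int_0^tS(t-s)(u\re N)\,ds\Big\|_X&\les(\|h\|_2+\|N'\|_Y)\|u\|_X,\\
\Big\|\int_0^tW(t-s)D(v\bar u)\,ds\Big\|_Y&\les\|u\|_X\|v\|_X.
\end{align*}
The same holds if the integrands are restricted to a time interval.
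\end{lem}
\begin{proof}
By Theorem \ref{thm1}(a) and duality, we have to estimate $\La(N_\mu,u_\la,v_{\la'})$. If $\la\ll\la'$, then $\mu\sim\la'$ and one factor has modulation $\ges\mu^2$. According as this factor is $N$, $v$ or $u$, we place $(N,u,v)$ in
\begin{gather*}
L^2L^2\times L^4L^6\times L^4L^3,\qquad L^8L^{8/3}\times L^{8/3}L^8\times L^2L^2,\\
\text{or}\qquad L^8L^{8/3}\times L^2L^{8/3}\times L^{8/3}L^4.
\end{gather*}
The Strichartz and Bernstein inequalities and \eqref{mod} give
\begin{equation}\label{HL}
|\La(N_\mu,u_\la,v_{\la'})|\les\mu^{-3/4}\la^{3/8}\|N_\mu\|_{V^2}\|u_\la\|_{V^2}\|v_{\la'}\|_{V^2}.
\end{equation}
The case $\la'\ll\la$ is symmetric. In both estimates of the lemma the weights cost at most $(\mu/\la)^{1/2}$, apart from the weight in $Y$. This leaves the factor $\mu^{-1/4}\la^{-1/8}$, which suffices.

Now let $\la\sim\la'\ges\mu$. For the first estimate we apply Theorem \ref{thm1}(c) to $Wh$ and Theorem \ref{thm1}(b) to $N'$, noting that
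\[
\sum_\mu(\mu^{-1/3}+\mu^{-1/4})\|N_\mu'\|_{V^2}\les\|N'\|_Y.
\]
For the second, Theorem \ref{thm1}(b) bounds the $V^2$ norm at frequency $\mu$ by
\[
\mu(\mu^{-1/3}+\mu^{-1/4})\bar\mu^{-1}\|u\|_X\|v\|_X\les\min(\mu^{2/3},\mu^{-1/4})\|u\|_X\|v\|_X.
\]
The last assertion follows from Lemma \ref{lem:V}(a).
\end{proof}

For small $(f,h)$, the contraction principle gives a unique solution $(u,N')$ in a small ball of $X\times Y$, depending in a Lipschitz way on the data. Each dyadic piece of $S(-t)u$ and $W(-t)N'$ is continuous and has finite $2$-variation, so it converges as $t\to\pm\infty$. The dyadic sums converge uniformly in $H^{1/2}\times L^2$. This proves \eqref{scat} for $s=1/2$.

For the same reason the Duhamel integrals converge at $\pm\infty$. So Lemma \ref{lem:nl} also holds with $\int_{\pm\infty}^t$ in place of $\int_0^t$, and the final state problem is solved by the same contraction. The two forms of $N'$ differ by a free wave which is small in $Y$. By uniqueness, the two Lipschitz maps between initial and scattering data are inverse to each other.

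\subsection{Scattering in the energy space}
By \cite{BC,GTV}, the system \eqref{Zak1} is locally well-posed in $H^1\times L^2$, higher regularity persists, and
\[
E(u,N)=\tfrac12\|\nabla u\|_2^2+\tfrac12\|N\|_2^2+\int|u|^2\re N\,dx
\]
is conserved. The last term is at most $C\|N\|_2\|u\|_3\|\nabla u\|_2$. So $E$ controls the $H^1$ norm as long as the solution is bounded in $H^{1/2}\times L^2$.

Take smooth data which are small in $H^{1/2}\times L^2$. Restrict the smooth solution to $[-T,T]$ and extend it by the free flows. It lies in $X\times Y$, with a norm that is continuous in $T$. By Lemma \ref{lem:nl} and a continuity argument it stays in the small ball, so it agrees with our solution on $[-T,T]$. Hence it is global and bounded in $H^1\times L^2$. By approximation and continuous dependence, the same is true for all $H^1\times L^2$ data which are small in $H^{1/2}\times L^2$.

Let $(f_+,h_+)$ be the scattering data of such a solution. Then $S(-t)u(t)\to f_+$ weakly in $H^1$. Since $\|u(t)\|_3\to0$, we have
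\begin{equation}\label{Elim}
\tfrac12\|\nabla u(t)\|_2^2\to E(u,N)-\tfrac12\|h_+\|_2^2.
\end{equation}

Conversely, assume only that $f_+\in H^1$. Let $(u^T,N^T)$ be the solution equal to $(S(T)f_+,W(T)h_+)$ at time $T$. Its energy tends to
\[
E_+=\tfrac12\|\nabla f_+\|_2^2+\tfrac12\|h_+\|_2^2.
\]
By \eqref{scat} and Lipschitz dependence on the data at time $T$, we have $(u^T,N^T)(0)\to(f,h)$ in $H^{1/2}\times L^2$. The functions $u^T(0)$ are bounded in $H^1$, so they converge weakly in $H^1$ and strongly in $L^4$. Hence $f\in H^1$ and $E(u,N)\le E_+$.

Together with \eqref{Elim}, this gives $\lim\|\nabla u(t)\|_2\le\|\nabla f_+\|_2$. So the weak convergence $S(-t)u(t)\to f_+$ in $H^1$ is strong. The case $t\to-\infty$ is the same, and Theorem \ref{thm2} is proved. \qed

\end{document}
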